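\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\inv}{^{-1}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sZ}{\mathscr{Z}}

\title{Iwasawa decompositions with rapid decay come from buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
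Suppose that a compactly generated locally compact group has a co-compact amenable subgroup and the property of rapid decay. We prove that it virtually acts on a product of symmetric spaces, Bruhat--Tits buildings and trees, co-compactly, transitively on the chambers at infinity and with stabilisers of polynomial growth.

No curvature, linearity or multiplicity condition is assumed. In particular, the two hypotheses characterise simple algebraic groups over local fields and boundary-$2$-transitive groups of trees among all compactly generated simple groups.
\end{abstract}
\maketitle

Consider a locally compact group $G$ generated by a compact symmetric identity neighbourhood $S$. We write $|g|$ for the word length and $\lambda$ for the regular representation.

\begin{defi*}
The group $G$ has \textbf{rapid decay} if there are constants $C,D$ such that $\|\lambda(f)\|\leq C r^D\|f\|_2$ for all $r\geq 1$ and all $f\in L^2(G)$ supported in $S^r$.
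\end{defi*}

The property was named by Jolissaint~\cite{Jo} after Haagerup had established it for free groups~\cite{Ha}. For semi-simple groups it goes back to Herz~\cite{He}, who derived it from two facts. The first is the Iwasawa decomposition, which supplies a co-compact amenable subgroup $P<G$. The second is Harish-Chandra's estimate
\begin{equation}\tag{HC}\label{HC}
\int_{S^r}\Xi(g)^2\,dg\ \leq\ C r^D, \kern8mm\text{where}\kern4mm \Xi(g)=\int_{G/P}\Big(\frac{dg\nu}{d\nu}\Big)^{1/2}d\nu
\end{equation}
and $\nu$ is a quasi-invariant measure with continuous Radon--Nikod\'ym cocycle. Conversely, for any co-compact amenable $P$, the representation $L^2(G/P)$ is weakly contained in $\lambda$. Testing rapid decay on the restriction of $\Xi$ to $S^r$ then gives~\eqref{HC}.

Monod discovered that the first fact can hold for purely abstract reasons: it does so for every Gelfand pair~\cite{Mo}. Caprace, Kalantar and Monod have conjectured that it holds for every second countable group of type~I~\cite{CKM}. One would therefore like to know what groups with a co-compact amenable subgroup look like. In~\cite{Mo} they are identified when a CAT(0) space is given in advance. Some hypothesis is needed, since the class contains all amenable groups. It also contains the restricted product of copies of $(\mathrm{PGL}_2(\QQ_p),\mathrm{PGL}_2(\ZZ_p))$ indexed by $\ZZ$, extended by the shift, whose Furstenberg boundary is an infinite product of projective lines.

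We show that Harish-Chandra's estimate suffices to create the geometry.

\begin{thm*}
Let $G$ be a compactly generated locally compact group with a co-compact amenable subgroup and with rapid decay.

Then an open subgroup of finite index acts continuously and co-compactly by isometries on a finite product $Y$ of symmetric spaces of non-compact type, Bruhat--Tits buildings and thick locally finite trees. The action is transitive on the chambers at infinity, and point stabilisers have polynomial growth.
\end{thm*}

Here a Bruhat--Tits building is the building of a simple algebraic group of rank at least two over a non-Archimedean local field. A group has polynomial growth if its compactly generated closed subgroups do.

\begin{cor}\label{cor:bnd}
In the setting of the Theorem, the Furstenberg boundary of $G$ is the space of chambers at infinity of $Y$.
\end{cor}

\begin{cor}\label{cor:simple}
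Let $G$ be a non-compact, compactly generated, topologically simple locally compact group. Then $G$ has both a co-compact amenable subgroup and rapid decay if and only if it is one of the following:
\begin{itemize}
\item a connected simple Lie group;
\item the group $\mathbf{G}(k)^+$ generated by the root groups of an adjoint simple algebraic group over a non-Archimedean local field;
\item a closed group of automorphisms of a thick locally finite tree, $2$-transitive on the boundary.
\end{itemize}
\end{cor}

The closest earlier results each concern one class of groups. For amenable $G$, the space $Y$ is a point and the Theorem is Jolissaint's observation that $G$ has polynomial growth. Connected Lie groups with rapid decay were determined by Chatterji--Pittet--Saloff-Coste~\cite{CPS}. Conclusions similar to ours, without assuming rapid decay, are due to Caprace--Cornulier--Monod--Tessera for hyperbolic groups~\cite{CCMT} and to Caprace--Monod for CAT(0) groups~\cite{CM}. The latter is the result used in~\cite{Mo}. In those works a Lie algebra or a non-positively curved space is part of the data. Here there is neither, and nothing is known at the outset about $P$ except that it is amenable.

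\begin{rem*}
If the conjecture of~\cite{CKM} holds, the Theorem describes all compactly generated groups of type~I with rapid decay. For non-amenable groups acting minimally on locally finite trees, type~I is known to be equivalent to $2$-transitivity on the boundary, by~\cite{CKM} and by Houdayer--Morando~\cite{HM}. We do not obtain a classification without rapid decay.
\end{rem*}

The substance of the Theorem is the totally disconnected case.

\begin{prop*}
Let $G$ be a compactly generated, second countable, totally disconnected locally compact group, and $P$ a closed co-compact amenable subgroup satisfying~\eqref{HC}.

Then an open subgroup $G_1$ of finite index acts continuously and co-compactly on a product $\sB$ of Bruhat--Tits buildings and thick locally finite trees, with compactly generated amenable stabilisers. The closure of its image is transitive on pairs of opposite chambers at infinity, and a finite index subgroup of $P$ fixes a chamber at infinity.
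\end{prop*}

The proof has three stages. An entropy estimate shows that $P$ is an extension of a locally elliptic group by a virtually nilpotent one. A counting argument then shows that $P$ is essentially a minimal parabolic subgroup. Finally we build a Tits system, along the lines of Chevalley's theory of Borel subgroups.

\medskip
\emph{Tidy subgroups.}
Until the Proposition is proved, all groups are totally disconnected and second countable. For $a\in G$, let $P_a$ be the set of $x$ for which $\{a^{-n}xa^n : n\geq 0\}$ is relatively compact. Let $\con(a)$ be the set of $x$ with $a^{-n}xa^n\to e$ (note the sign), and let $L_a=P_a\cap P_{a\inv}$. For a compact open subgroup $U$, put
\[
w(g)=[U:U\cap gUg\inv],\kern6mm U_\pm=U_\pm(a)=\bigcap_{n\geq 0}a^{\pm n}Ua^{\mp n},\kern6mm U_0=U_+\cap U_-.
\]
The function $w$ is submultiplicative, and changes by a bounded factor when $U$ is changed. The subgroup $U$ is \textbf{tidy} for $a$ if it minimises $w(a)$; the minimum is the \textbf{scale} $s(a\inv)$. We use the following results of Willis' theory \cite{W94,W01,BW,CRW}, the last being from \cite[\S6]{W04} and \cite[Thm.~4.9]{SW}.

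\begin{itemize}
\item[(W1)] $P_a$ is a closed subgroup, $\con(a)$ is normal in it, and $P_a=L_a\,\con(a)$. Quotient maps send contraction groups onto contraction groups. If all contraction groups are trivial, $G$ is unimodular.
\item[(W2)] A subgroup $U$ tidy for $a$ is tidy for all $a^n$, $n\in\ZZ$. It satisfies $w(a^n)=w(a)^n$ for $n\geq0$, $U=U_+U_-$ and $U_\pm=U\cap P_{a^{\pm1}}$. The group $\bigcup_n a^nU_+a^{-n}$ is closed, and it is compact if and only if $s(a)=1$. Every compact open subgroup has an open subgroup with $U=U_+U_-$.
\item[(W3)] The group $\overline{\con(a)}\cap L_a$ is compact and is the closure of $\con(a)\cap L_a$. Each of its neighbourhoods contains a tidy subgroup.
\item[(W4)] Call $A<G$ \textbf{flat} if it is closed and has a compact normal subgroup $M$ with $A/M\cong\ZZ^\ell$. Then some $U$ is tidy for all elements of $A$. Moreover $\log s=\sum_j\max(0,\alpha_j)$ on $A$, for finitely many non-zero linear forms $\alpha_j$ on $\fa=(A/M)\otimes\RR$ with rational kernels.
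\end{itemize}

The kernels in (W4) are the \textbf{walls}; they cut $\fa$ into facets, and the open facets are the chambers. We say that $h\in A$ lies in a subset of $\fa$ if its image does. The groups $P_h$ and $\con(h)$ are normalised by $A$ and depend only on the ray spanned by $h$. Moreover $P_h\cap P_{h'}\subset P_{hh'}$, because compact subsets of $P_h$ have bounded backward orbits. We shall need two further consequences; for the first, compare~\cite{CRW}.

\begin{itemize}
\item[(W5)] If $U$ is tidy for $a$, every $x\in Ua$ is conjugate under $U$ to an element of $aU_0$. In particular $s(x)=s(a)$.
\item[(W6)] In (W4), if $h$ lies in the closure of the facet of $c$, then $U_\pm(c)\subset U_\pm(h)$.
\end{itemize}

For (W5), call \emph{path} a sequence of cosets $g_kU$ with $g_k\inv g_{k+1}\in UaU$. The group $U_-$ fixes $a^{-k}U$ for $k\geq0$ and is transitive on $UaU/U$. Hence $G$ is transitive on paths of each finite length. By compactness, some $u\in U$ maps $(a^kU)_{k\in\ZZ}$ to $(x^kU)_{k\in\ZZ}$. Then $a\inv u\inv xu$ fixes every $a^kU$.

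For (W6), given $n$ we can write $c^m=h^nh'$ with $m$ large and $h'$ in the same closed facet. Thus $w(c^m)=w(h^n)w(h')$. Comparing indices forces $U\cap c^mUc^{-m}\subset h^nUh^{-n}$. The same applies to the inverses.

\medskip
\emph{Jacobians.}
Let $Q<G$ be closed and co-compact. A compact open subgroup $U$ has finitely many orbits in $G/Q$, all open. Unless stated otherwise, $\nu$ is the $U$-invariant measure giving mass one to each orbit, and $J(g,x)=(dg\nu/d\nu)(x)$. With $V=U\cap gUg\inv$ we have $J(g,x)=g\nu(Vx)/\nu(Vx)$. Therefore
\begin{equation}\label{eq:J}
J(g,x)\leq w(g),\kern4mm\text{with equality iff}\kern3mm U\cap G_x\subset gUg\inv \text{ and } gUg\inv x\subset Ux.
\end{equation}
The value $\Delta_Q(q)$ of $J(q,\cdot)$ at the base point is a character of $Q$ which does not depend on $U$. By~\eqref{eq:J} we have $\Delta_Q(q)\leq s(q\inv)$.

From now on $G$ and $P$ are as in the Proposition, and $X=G/P$ with base point $x_0$. Fix a compact open subgroup $K$; we may assume $S=KSK$. The letters $C,D$ denote constants that may change from line to line.

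Let $T_g$ be the uniform probability on $KgK$. Then
\begin{equation}\label{eq:norm}
C\inv\,\Xi(g)\leq\|\lambda(T_g)\|\leq C\,\Xi(g).
\end{equation}
The first inequality is weak containment. For the second, Herz's majorisation principle~\cite{He} bounds $\|\lambda(T_g)\|$ by the norm of $T_g$ on $L^2(X)$, where it is a non-negative matrix indexed by $K\backslash X$ whose entries sum to $\Xi(g)$. In particular~\eqref{HC} holds for every co-compact amenable subgroup.

Next, $\Xi(g)=\int J(g,\cdot)^{-1/2}\,d(g\nu)\geq w(g)^{-1/2}$, and $\Xi(g)=\Xi(g\inv)$. Integrating over $KgK$, we see from~\eqref{HC} that the modular function $w(g)/w(g\inv)$ is polynomially bounded. So $G$ is unimodular and $s(g)=s(g\inv)$. We also obtain
\begin{equation}\label{eq:PG}
\#\,K\backslash S^r/K\leq Cr^D \kern6mm\text{and}\kern6mm \Xi(g)\leq C(1+|g|)^D\,w(g)^{-1/2}.
\end{equation}

\medskip
\emph{The structure of $P$.}
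The use of entropy increments below is in the tradition of~\cite{KV,BDKY}.

\begin{lem}\label{lem:ent}
For all large $t$ there is a $(K\cap P)$-invariant probability measure $m_t$ on $G/K$ with entropy $\Ent(m_t)\leq C\log t$, such that $\|pm_t-m_t\|_1\leq |p|/t$ for all $p\in P$.
\end{lem}

\begin{proof}
Let $\mu$ be the uniform probability on $S$. It induces an irreducible Markov chain on $K\backslash X$. In this proof we rescale $\nu$ on each $K$-orbit so that it becomes a $\mu$-stationary probability. Define probabilities on $G/K$ by $m_n^x(gK)=\mu^{*n}(gK)J(g,x)$. They satisfy $m_n^{kx}=k\,m_n^x$ for $k\in K$, and
\[
m_{n+1}^x=\int J(g,x)\ g\,m_n^{g\inv x}\,d\mu(g).
\]
Let $E_n=\int\Ent(m_n^x)\,d\nu(x)$. Jensen's inequality gives $-\int\log J(g,\cdot)\,d(g\nu)\leq\log\Xi(g)^2$. Applying it once more,
\[
E_n\ \leq\ \sum_{gK}\mu^{*n}(gK)\log\frac{\Xi(g)^2}{\mu^{*n}(gK)}\ \leq\ \log\sum_{gK\subset S^n}\Xi(g)^2\ \leq\ C\log(n+1).
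\]
On the other hand, $E_{n+1}-E_n$ is the integral against $J\,d\mu\,d\nu$ of the relative entropy of $g\,m_n^{g\inv x}$ with respect to $m_{n+1}^x$. The sets $S/K$ and $K\backslash X$ are finite. So Pinsker's inequality gives, for \emph{all} $g\in S$ and $x\in X$,
\[
\|g\,m_n^{g\inv x}-m_{n+1}^x\|_1^2\leq C(E_{n+1}-E_n).
\]
For some $n\leq t^3$ the right hand side is at most $Ct^{-3}\log t$. Comparing with the case $g=e$, we get $\|g\,m_n^{g\inv x}-m_n^x\|_1\leq 1/t$ for $g\in S$ when $t$ is large. By induction the same quantity is at most $|g|/t$ for all $g\in G$. Take $m_t=m_n^{x_0}$.
\end{proof}

Recall that a group is \textbf{locally elliptic} if each compact subset lies in a compact subgroup.

\begin{lem}\label{lem:nil}
The group $P$ has an open, normal, locally elliptic subgroup $N$ such that $P/N$ is virtually nilpotent.
\end{lem}

\begin{proof}
Say that a property of $v\in G/K$ is \emph{typical} if its $m_t$-probability tends to one as $t\to\infty$. Let $N_0$ be the set of $x\in P$ such that, for every open subgroup $U$ of $K\cap P$, typically $xv\in Uv$. It is closed, and it is invariant under conjugation by Lemma~\ref{lem:ent}. The set $xU$ is covered by finitely many cosets $Uxu$ with $u\in U$, and $m_t$ is $U$-invariant. Hence, for $x\in N_0$, typically $xUv=Uv$. It follows that $N_0$ is a subgroup, and that each compact subset of $N_0$ preserves some finite set $Uv$. Thus $N_0$ is locally elliptic.

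We claim that $N_0$ contains the contraction group in $P$ of every $a\in P$. Given $U$, set $W_j=\bigcap_{n\geq j}a^nUa^{-n}$. These groups increase with $j$, with constant index $q$, and their union contains the contraction group. Let $Z_j$ be the set of $v$ with $W_{j+1}v\neq W_jv$, so that $Z_j=a^jZ_0$. Each $W_j$-orbit in $W_{j+1}v$ occupies a proportion at least $1/q$ of it. So for $v\in Z_j$ we have $|W_jv|\leq(1-1/q)|W_{j+1}v|$. Since $m_t$ is constant on $W_0$-orbits,
\[
\sum_{j<0}m_t(Z_j)\leq C\int\log|W_0v|\,dm_t(v)\leq C\,\Ent(m_t)\leq C\log t.
\]
But $|m_t(Z_j)-m_t(Z_k)|\leq|j-k|\,|a|/t$. Averaging over $-\sqrt t\leq j<0$ shows that $m_t(Z_k)\to0$ for each fixed $k$. Hence, for each $k\geq 0$, typically $W_kv=W_0v\subset Uv$. This proves the claim.

By (W1), the group $P/N_0$ is unimodular. It acts on $N_0\backslash G/K$ with finitely many orbits and compact open stabilisers, so the stabilisers have bounded Haar measure. We now argue as in~\cite{CS}. The image of $m_t$ has entropy at most $C\log t$, so it gives mass at least $3/4$ to a set $F$ with $|F|\leq t^{4C}$. If $|p|\leq t/4$, then $pF$ meets $F$. The image in $P/N_0$ of the ball of radius $t/4$ is therefore covered by $|F|^2$ cosets of stabilisers.

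Thus $P/N_0$, which is compactly generated, has polynomial growth. By the theorem of Gromov and Losert~\cite{Gr,Lo}, it has a compact open normal subgroup with virtually nilpotent quotient. Its pre-image $N$ is locally elliptic, being an extension of locally elliptic groups.
\end{proof}

Passing to a finite index subgroup of $P$, we assume that $\Lambda=P/N$ is torsion-free and nilpotent. We call $c\in P$ \textbf{dominant} if $\Delta_P(c)=s(c)$, and \textbf{neutral} if $s(c)=1$. Neutral elements are dominant. The \textbf{defect} $\delta(p)=\log w(p)-\log\Delta_P(p)$, computed with $K$, is non-negative and subadditive on $P$. An element $c$ is dominant exactly when $\delta(c^n)$ is bounded for $n\geq0$.

The sum of $J(g,x_0)$ over the cosets $gK$ in a double coset is at most $Cw(g)$. So each double coset contains at most $Ce^\tau$ cosets $pK$ with $\delta(p)\leq\tau$. By~\eqref{eq:PG},
\begin{equation}\label{eq:count}
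\#\{pK : p\in P,\ |p|\leq r,\ \delta(p)\leq\tau\}\leq Ce^\tau r^D .
\end{equation}
The first part of the next proof adapts Milnor's argument for solvable groups~\cite{Mi}.

\begin{lem}\label{lem:milnor}
\begin{itemize}
\item[(i)] Let $c$ be dominant. Every compact subset of $N$ lies in a compact open subgroup $M<N$ with $c\inv Mc\subset M$. Consequently, being dominant or neutral depends only on the class in $\Lambda$. If the class of $c$ is central, then $P\subset P_c$.
\item[(ii)] Let $c_1,\ldots,c_k$ be dominant with commuting classes, and let $c=c_1\cdots c_k$. Then $P\cap L_c$ has a flat subgroup $A\ni c$ which maps onto the group generated by these classes, with compact kernel. If the classes generate $\Lambda$, we can arrange that $P=A\,(P\cap\con(c))$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Start with a compact open subgroup $M_0<N$ containing $K\cap P$ and the given set. Let $M_j$ be the compact group generated by the $c^{-i}M_0c^i$ for $0\leq i\leq j$. If $M_j=M_{j-1}$ for some $j$, this group will do.

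Otherwise, choose $x_j\in M_0$ with $y_j=c^{-j}x_jc^j\notin M_{j-1}$ for every $j\geq1$. Fix $k>D$. For $n\geq j_1>\cdots>j_k\geq1$, consider
\[
c^n\,y_{j_1}\cdots y_{j_k}=c^{n-j_1}x_{j_1}c^{j_1-j_2}x_{j_2}\cdots x_{j_k}c^{j_k}.
\]
These elements have length $O(n)$, and their defect is bounded independently of $n$. They are pairwise distinct modulo $M_0$: in a coincidence the largest indices must agree, and one cancels and repeats. There are $\binom nk$ of them, which contradicts~\eqref{eq:count}.

For $x\in M$ we now have $(cx)^n\in c^nM$, so $cx$ is dominant. If $c\inv pc\in p M$, then $c^{-n}pc^n\in pM$ for all $n\geq0$.

(ii) Take a compact open $M_0<N$ containing the commutators $c_i\inv c_j\inv c_ic_j$. Enlarge it as in (i), successively for $c_1,\ldots,c_k$. Each step preserves the inclusions obtained before, since $c_j^nc_i\in c_ic_j^nM'$ whenever $M'$ contains the commutators and $c_j\inv M'c_j\subset M'$. We obtain $M$ with $c_i\inv Mc_i\subset M$ for all $i$, and the cosets $c_iM$ commute.

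Hence $N'=\bigcup_nc^nMc^{-n}$ is normal in $P'=\langle M,c_1,\ldots,c_k\rangle$ with abelian quotient, and $P'\subset P_c$. By (W1), the group $A=P'\cap L_c$ satisfies $P'=A\,(P'\cap\con(c))$. A bounded $c$-orbit in $N'$ lies in some $c^nMc^{-n}$, hence in $M$. So $A\cap N'$ is compact. The group $(P'\cap N)/N'$ is finitely generated, abelian and torsion, so $A\cap N$ is compact too. If the classes generate $\Lambda$, then $P'=P$ for $M_0$ large, as $P$ is compactly generated.
\end{proof}

On such a flat group, $\log s$ is a seminorm and dominates the linear form $\log\Delta_P$. Its dominant elements therefore form a convex cone, and its neutral elements a subgroup.

The next lemma produces dominant elements. It is valid for any co-compact amenable $P$.

\begin{lem}\label{lem:close}
Let $b\in G$ be such that $P\subset P_b$, let $x\in P_b$, and put $g=xb^k$ with $k$ large enough. Then there are a subgroup $U$ tidy for $g$, an integer $m\geq1$ and a dominant $c\in P$ such that $c$ is conjugate to an element of $Ug^m$ and $\Delta_{P_b}(c)=\Delta_{P_b}(g)^m$.
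\end{lem}

\begin{proof}
Let $y_0$ be the base point of $G/P_b$, and let $\Omega$ be its orbit under a subgroup tidy for $b$. The neighbourhoods $b^n\Omega$ decrease to $y_0$. The elements $b^{-j}xb^j$, $j\geq0$, fix $y_0$ and lie in a compact set. So for $k$ large they all map $b^k\Omega$ into $b\Omega$. Thus $gb^j\Omega\subset b^{j+1}\Omega$, and $g^n\Omega$ shrinks to $y_0$.

It follows that $\con(g)$ fixes $y_0$. By (W3) there is $U$ tidy for $g$ with $Uy_0\subset\Omega$. Then $U_+y_0\subset g^n\Omega$ for all $n$, so $U_+$ fixes $y_0$ and $gUy_0\subset Uy_0$.

Compute Jacobians with $U$, write $s=s(g)$, and let $W\subset X$ be the pre-image of $Uy_0$. We have $\Xi(g^n)\geq\int_{g^nW}J(g^n,\cdot)^{-1/2}\,d(g^n\nu)$. By~\eqref{eq:PG} there is, for each $n$, a point $z\in g^nW$ with
\[
\prod_{j=0}^{n-1}J(g,g^{-j}z)=J(g^n,z)\geq s^n/(Cn^{D}).
\]
The function $J(g,\cdot)$ takes finitely many values, all at most $s$. So all but $O(\log n)$ of the factors equal $s$. For $n$ large there is a run of more than $|U\backslash X|$ consecutive factors equal to $s$, and two of the points in this run lie in the same $U$-orbit. We obtain $z'\in W$, $m\geq1$ and $u\in U$ with $g^mz'=uz'$ and $J(g^m,uz')=s^m$.

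The element $u\inv g^m$ fixes $z'$ with Jacobian $s^m$, which is its scale by (W5). Conjugating $z'$ to $x_0$ gives a dominant element $c$. Finally, $\Delta_{P_b}(c)$ is the Jacobian of $g^m$ on $G/P_b$ at a point of $g^mUy_0$. This set is an orbit of $g^mU_-g^{-m}\subset U\cap g^mUg^{-m}$, so the Jacobian is constant on it.
\end{proof}

Taking $P=P_b$, we get $s(xb^k)=\Delta_{P_b}(xb^k)$ for large $k$. If $b$ belongs to a flat group, it follows by convexity that $\log s$ is linear near $b$. Thus:
\begin{equation}\label{eq:wall}
\text{if $P_b$ is co-compact and amenable, then $b$ lies on no wall.}
\end{equation}

\begin{lem}\label{lem:central}
Suppose that no non-trivial central class of $\Lambda$ is neutral. Then all dominant classes are central.
\end{lem}

\begin{proof}
Suppose that $\gamma\in\Lambda$ is dominant and not central. Let $Z_i$ be the last term of the upper central series centralised by $\gamma$, and choose $p\in Z_{i+1}$ not commuting with $\gamma$. The normal closure of $\gamma$ centralises $Z_i$. Its intersection $\sZ$ with $Z_i$ is therefore an abelian normal subgroup of $\Lambda$, centralised by $\gamma$.

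The conjugates $\gamma_k=p^{-k}\gamma p^k$ lie in $\gamma\sZ$, so they commute. They generate a free abelian group of finite rank on which $p$ acts unipotently, and $k\mapsto\gamma_k$ is a polynomial map. By Lemma~\ref{lem:milnor}, $\log s$ defines a seminorm on this group, and it takes the constant value $\log\Delta_P(\gamma)$ on the $\gamma_k$. A polynomial map which is bounded for a seminorm is constant modulo its kernel. Hence $\gamma_1\gamma_0\inv$ is a non-trivial neutral element of $\sZ$.

The neutral elements of $\sZ$ thus form a non-trivial normal subgroup of $\Lambda$. Such a subgroup meets the centre, a contradiction.
\end{proof}

We call $(G,P)$ \textbf{reduced} if the hypothesis of Lemma~\ref{lem:central} holds. In that case $\Lambda$ has no non-trivial neutral class at all.

\begin{lem}\label{lem:reg}
Let $(G,P)$ be reduced. Then every element of scale one lies in a compact subgroup. Moreover, there is $a\in P$ such that $P\subset P_a$ and $L_a$ has a compact open normal subgroup with finitely generated, virtually abelian quotient.
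\end{lem}

\begin{proof}
Let $s(g)=1$. By Lemma~\ref{lem:close} with $b=e$, an element of $Ug^m$ is conjugate to a neutral element of $P$, which lies in $N$. Since $g$ normalises $U$, the first statement follows.

Let $\Lambda'$ be the central subgroup generated by all dominant classes. Choose dominant $c_1,\ldots,c_k$ generating it, and let $c$ and $A$ be as in Lemma~\ref{lem:milnor}(ii). Then $c$ is interior to the dominant cone of $A$, so that the closure of its facet is this cone. Also $P\subset P_c$.

We claim that $\Delta_{P_c}(h)=s(h)$ for every dominant $h\in P$. Both sides depend only on the class, so we may take $h\in A$. Let $U$ be tidy for $A$. By (W6), $U\cap P_c\subset U_+(h)\subset hUh\inv$. By~\eqref{eq:J} on $X$ we have $hUx_0\subset Ux_0$, and this inclusion descends to $G/P_c$. The claim follows from~\eqref{eq:J} on $G/P_c$.

Now let $x\in P$ and $g=xc^n$ with $n$ large. Lemma~\ref{lem:close}, (W5) and the claim give $s(g)=\Delta_{P_c}(g)$. Thus $\Delta_P(g)\leq\Delta_{P_c}(g)$. The two characters agree on $c$, so $\Delta_P(x)\leq\Delta_{P_c}(x)$. As this holds for $x\inv$ too, they coincide on $P$. Therefore $g$ is dominant, and the class of $x$ lies in $\Lambda'$.

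So $\Lambda'=\Lambda$, and we may assume $P\subset A\,\con(c)$. Since $P$ is co-compact in $P_c$, the image of $A$ in $P_c/\overline{\con(c)}$ is co-compact. By (W1) and (W3), $A$ is co-compact in $L_c$. Hence $L_c$ is compactly generated of polynomial growth. By~\cite{Lo} it has a compact open normal subgroup, and $A$ has finite index modulo that subgroup. Take $a=c$.
\end{proof}

\medskip
\emph{The Tits system.}
Assume that $(G,P)$ is reduced and let $a$ be as in Lemma~\ref{lem:reg}. From now on, $A$ denotes the group of all elements of $L_a$ whose conjugacy class in $L_a$ is relatively compact. It has finite index and is flat; let $M$, $\fa$ and $U$ be as in (W4). Replacing $a$ by a power, we assume $a\in A$. By Lemma~\ref{lem:reg}, $\log s$ is a norm on $\fa$.

An element normalising $A$ belongs to $P_h$, where $h\in A$, if and only if it fixes $h$ in $\fa$. It follows that $A=\bigcap_{h\in A}L_h$. It also follows that $N_G(A)/A$ acts faithfully on $\fa$. This group preserves the lattice, the norm and the walls, so it is finite.

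By~\eqref{eq:wall}, $a$ lies in a chamber $\sC$. Define
\[
B=\bigcap_{h\in\overline{\sC}}P_h .
\]
By (W6), $B$ contains $U_+(a)$. As it is normalised by $a$, it contains $\con(a)$. Moreover $B\cap L_a=A$. Thus $B=A\,\con(a)$ has finite index in $P_a$, and is co-compact and amenable.

Let $F$ be a facet of codimension one of $\sC$, spanning the wall $H$, and fix $b\in F$. Let $A_H$ be the group of elements of $A$ in $H$. Put
\[
\Gamma=\bigcap_{h\in H}L_h,\kern6mm B^\pm=\Gamma\cap P_{a^{\pm1}},\kern6mm R=\overline{\con(b)},\kern6mm V=U\cap L_b .
\]
By (W6), $U_0(h)=V$ for all $h\in F$. So $A_H$ normalises $V$, and $V\subset\Gamma$ is open in $L_b$. For $h\in A$ outside $H$ we have $\Gamma\cap L_h=A$, and $\Gamma\cap P_h$ is $B^+$ or $B^-$ according to the side of $H$ on which $h$ lies.

\begin{lem}\label{lem:rk1}
We have $B=B^+R$. There is $\sigma\in\Gamma$ normalising $A$ and acting on $\fa$ as a reflection in $H$, with $\Gamma=B^+\sqcup B^+\sigma B^+$. The space $\Gamma/B^+$ is the boundary of a thick locally finite tree on which $\Gamma$ acts continuously and $A_H$ has bounded orbits.
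\end{lem}

\begin{proof}
Choose an open subgroup $V'$ of $U\cap R$ with $V'=V'_+V'_-$ for the action of $a$ on $R$. By (W6), $V'_-\subset U_-(b)\cap R\subset L_b\cap R$. The last group is compact and normalised by $a$, so $V'\subset U\cap P_a\subset B$. Conjugating by $b$ gives $R\subset B$, whence $B=(B\cap L_b)R$.

Each $h\in F$ normalises $V$, so it permutes $L_b/V$ and $L_b\cap P_h=L_b\cap L_h$. Therefore $B\cap L_b\subset B^+$. The reverse inclusion holds because $\overline{\sC}$ lies on one side of $H$. So $B=B^+R$. The group $Q=\Gamma R$ is open in $P_b$ and contains $B$; hence $X_F=\Gamma/B^+\cong Q/B$ is compact. Let $\xi$ be its base point.

Let $U'<\Gamma$ be tidy for $a$ in $\Gamma$. The scale of $a\inv$ in $\Gamma$ exceeds one. Otherwise $U'\subset B^+$, so that $B$ would be open, hence of finite index, in $P_b$. This would contradict~\eqref{eq:wall}. In particular the orbit $B^-\xi\cong B^-/A$ is not compact.

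We claim that if $x\in X_F$ and $a^mx\in U'x$ for some $m\geq1$, then $x\in U'N_\Gamma(A)\xi$. By (W5), after translating $x$ by $U'$, it is fixed by some $h_1\in a^mM$. Write $x=\gamma\xi$, so that $g=\gamma\inv h_1\gamma\in B^+$. Multiplying $\gamma$ by a power of $a$, we can assume $g\in h(U\cap B^+)$ with $h\in A$. If $h$ were in $H$, then $g$ would normalise $V=U\cap\Gamma$, contrary to the previous paragraph. So $h\notin H$, and $U\cap B^+$ is contracted into itself by $h$ or $h\inv$, hence is tidy for $h$ in $B^+$. By (W5) we can change $\gamma$ within $\gamma B^+$ so that $g\in A$. Now $\gamma$ conjugates $\Gamma\cap L_g=A$ to $\Gamma\cap L_{h_1}=A$, as claimed.

There are finitely many $U'$-orbits in $X_F$. So for every $x$ we have $a^nx\in U'N_\Gamma(A)\xi$ for all large $n$. The finite group $N_\Gamma(A)/A$ fixes $H$ pointwise, so it has order at most two. If $a^nx\in U'\xi=U'_-\xi$ for some $n$, then $x\in B^-\xi$. This cannot hold for all $x$, as $X_F$ is compact. Hence $N_\Gamma(A)=A\sqcup\sigma A$, where $\sigma$ acts as a reflection and exchanges $B^+$ and $B^-$.

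If $x\notin B^-\xi$, then $a^nx\in U'\sigma\xi=U'_+\sigma\xi$ for all large $n$. Since $a^{-k}U'_+a^k$ decreases to $U'_0\subset A$, this forces $x=\sigma\xi$. So $X_F=B^-\xi\sqcup\{\sigma\xi\}$, which is the required decomposition of $\Gamma$.

Finally, each element of $A_H$ has finite orbits on $\Gamma/V$ by conjugation. So the open subgroup $O=VA_H$ is commensurated by $\Gamma$. The group $B^+$ is an ascending HNN extension of $O\cap B^+$, with finite index, and with a stable letter generating $A/A_H\cong\ZZ$. It is compactly generated and co-compact in $\Gamma$. Therefore $\Gamma/O$ is the vertex set of a connected locally finite $\Gamma$-graph which is $B^+$-equivariantly quasi-isometric to the Bass--Serre tree of this extension.

A compactly generated totally disconnected group which is quasi-isometric to a tree acts properly and co-compactly on a locally finite tree~\cite{KM}. Apply this to the closure of the image of $\Gamma$ in the automorphism group of the graph. We get a tree $T$, which we may take minimal and thick, on which $O$ has bounded orbits.

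The group $B^+$ fixes the attracting end of $a$ and is transitive on the other ends. The element $\sigma$ moves this end, because it is repelling for $\sigma a\sigma\inv$. Since $B^+$ is a maximal subgroup of $\Gamma$, we conclude that $\partial T\cong X_F$.
\end{proof}

Let $\sN$ be generated by $A$ and the elements $\sigma$ attached to all such facets $F$. The finite reflection group $\sN/A$ preserves the walls and contains the reflections in the walls bounding $\sC$. So it is transitive on chambers, its mirrors are exactly the walls, and the $\sigma$ are its Coxeter generators. The group $G_1=\langle B,\sN\rangle$ contains $U_+(a)$ and $U_-(a)$. It is thus open and co-compact, hence of finite index.

We check that $(B,\sN)$ is a Tits system in $G_1$. We have $B\cap\sN=A$ and $\sigma B\sigma\neq B$. Let $n\in\sN$. If $n\sC$ lies on the same side of $H$ as $\sC$, then $B^+\subset nBn\inv$, and so
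\[
\sigma Bn=R\sigma B^+n\subset B\sigma nB .
\]
Otherwise this applies to $\sigma n$. Since $\sigma B\sigma\subset Q=B\cup B\sigma B$, we then get $\sigma Bn\subset B\sigma nB\cup BnB$.

We obtain a thick spherical building with chamber set $G_1/B$, on which $G_1$ is strongly transitive. Each standard parabolic subgroup is a finite product of the groups $Q$, hence closed. So the building is compact and totally disconnected. Its panels are the infinite sets $X_F$.

\begin{lem}\label{lem:bt}
Each irreducible component of this building is the building at infinity of a thick locally finite tree or of a Bruhat--Tits building, on which $G_1$ acts continuously.
\end{lem}

\begin{proof}
Consider a component of rank one, with chamber set $X_F$. The group $G_1$ is generated by $Q=\Gamma R$ and the groups $\sigma'B\sigma'=B^+\,\sigma'R\sigma'$, where $\sigma'$ runs through the other generators. As $R$ acts trivially on $X_F$, the image of $G_1$ equals that of $\Gamma$. Lemma~\ref{lem:rk1} provides the tree.

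For the other components we use the theorem of Grundh\"ofer--Kramer--Van Maldeghem--Weiss~\cite{GKVW}. It says that an infinite, irreducible, compact totally disconnected Moufang building of rank at least two is, with its topology, the building at infinity of a locally finite Bruhat--Tits building. Automorphisms extend to the latter (see also~\cite{We}). In all cases, continuity follows from the closed graph theorem. In rank at least three the Moufang property is automatic~\cite{Ti}. It remains to verify it for a generalised $m$-gon with $m\geq3$. As in~\cite{CM}, root elations will come from contraction groups.

Let $\pi_j$, $j\in\ZZ/2m$, be the consecutive panels of the standard apartment. Transporting Lemma~\ref{lem:rk1} by $\sN$, each $\pi_j$ comes with a facet $F_j$, a wall $H_j$ and a tree $T_j$. Let $K_j$ be the kernel of $M$ on $\pi_j$, and let $K_*$ be its kernel on the polygon. By Tits' rigidity theorem~\cite[4.1.1]{Ti}, $K_j\cap K_{j+1}=K_*$.

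The group $A_{H_j}$ has bounded orbits in $T_j$, so it acts equicontinuously on $M/K_j$ by conjugation. Two distinct walls span $\fa$. Hence all of $A$ acts equicontinuously on $K_1/K_*$, which embeds both in $M/K_0$ and in $M/K_2$; here we use $m\geq3$. The same holds for $K_2/K_*$, and for $M/K_1K_2$, which is a quotient of both $M/K_1$ and $M/K_2$. Equicontinuous actions have trivial contraction groups. Therefore $M\cap\con(h)\subset K_*$ for every $h\in A$.

Consider the root with interior panels $\pi_1,\ldots,\pi_{m-1}$. Let $\Gamma$ and $B^+$ correspond to its wall $H_0$ and its side, and choose $b_j\in F_j$. The group $Z=\Gamma\cap\con(b_1)$ fixes the root and satisfies $B^+=AZ$. By Lemma~\ref{lem:rk1} it is transitive on the apartments containing the root.

Let $z\in Z$ and $0<j<m$. The sequence $b_j^{-n}zb_j^n$ is bounded. Its limit points lie in $\overline{Z}\cap L_{b_j}=\overline Z\cap A$. By (W3) this is the closure of $Z\cap M$, so it lies in $K_*$. The image of the sequence in $\Aut(T_j)$ therefore tends to the identity. Since $b_j$ lies in a compact subgroup of $\Aut(T_j)$, the element $z$ acts trivially on $\pi_j$. Thus $Z$ consists of root elations, and the polygon is Moufang.
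\end{proof}

\begin{proof}[Proof of the Proposition]
Assume first that $(G,P)$ is reduced, and let $\sB$ be the product of the spaces given by Lemma~\ref{lem:bt}. The statements about chambers at infinity are clear, since $P\subset P_a$ and $[P_a:B]<\infty$.

The group $A$ translates an apartment of $\sB$, whose dimension is $\dim\fa$. An element $h\in A\setminus M$ lies in the closure of some chamber of $\fa$ and has $s(h)>1$. It therefore maps the $U$-orbit of the corresponding point of $G_1/B$ strictly into itself. So it is not equicontinuous at infinity and fixes no point of $\sB$. Hence $A/M$ acts as a lattice of translations. The $B$-translates of the apartment cover $\sB$, so the action is co-compact.

Let $O$ be the stabiliser of a vertex. Its orbits in $G_1/B$ are open, hence compact, so $O\cap B$ is co-compact in $O$. The image of $O\cap B$ in $\Aut(\sB)$ is relatively compact and fixes a chamber at infinity. Its orbits in the set $B/A$ of opposite chambers are thus open and relatively compact, hence compact. So the compact group $O\cap A$ is co-compact in $O$, and $O$ is compact.

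In general we argue by induction on the Hirsch length of $\Lambda$. Suppose that $z\in P$ is neutral, with non-trivial central class. It normalises a tidy subgroup $V$, so $P_z=L_z$ is open. By Lemma~\ref{lem:milnor} it contains $P$, and hence has finite index in $G$. For $g\in L_z$, some power of $z$ fixes $gV$ by conjugation. Thus the open amenable subgroup $O=V\langle z\rangle$ is commensurated by $L_z$.

Let $\overline G$ be the closure of the image of $L_z$ in the permutation group of $L_z/O$. It is compactly generated, totally disconnected and locally compact. The closure $\overline O$ is a compact open subgroup, and $\overline P$ is co-compact and amenable.

The representation $\ell^2(L_z/O)$ is weakly contained in the regular one. So the norm of the uniform measure on $\overline Og\overline O$ in the regular representation of $\overline G$ is at most $C\|\lambda(T_g)\|$. Since $O$ is commensurated, the ball of radius $r$ in $\overline G$ is covered by the cosets $g\overline O$ with $|g|\leq Cr$. By~\eqref{eq:norm}, whose proof did not use~\eqref{HC}, the estimate~\eqref{HC} holds for $\overline G$.

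The discrete quotient of $\overline P$ given by Lemma~\ref{lem:nil} is a quotient of $P$ in which $N$ has finite image and $z$ has finite order. Its Hirsch length is therefore smaller, and the Proposition holds for $\overline G$.

We pull the action back. As the image in $\overline G$ is dense, only the statement on stabilisers needs comment. Let $O'$ be the pre-image of a compactly generated amenable open subgroup $E<\overline G$. Then $O'/(O'\cap O)=E/(E\cap\overline O)$, and $O'\cap O$ has finite index in $O$. Hence $O'$ is compactly generated. It is amenable because this coset space carries an invariant mean.
\end{proof}

\begin{proof}[Proof of the Theorem and of Corollary~\ref{cor:bnd}]
Dividing by a compact normal subgroup, we may assume that $G$ is second countable. The quotient of $G$ by its amenable radical has a finite index open subgroup $G_c\times G_d$, where $G_c$ is a connected semi-simple Lie group with trivial centre and no compact factor, and $G_d$ is totally disconnected~\cite[Thm.~3.3.3]{BM}. We pass to its pre-image in $G$.

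Each factor has a co-compact amenable subgroup. The pre-image $P$ of their product is co-compact and amenable in $G$, so it satisfies~\eqref{HC}. The function $\Xi$ of $G$ is the product of the functions $\Xi$ of the two factors. Hence~\eqref{HC} holds for $G_d$, and the Proposition applies. Let $Y$ be the product of $\sB$ with the symmetric space of $G_c$.

The orbit of some chamber at infinity of $\sB$ is compact, since its stabiliser is co-compact. It is also dense, so the action is transitive. On an amenable open subgroup of $G_d$, the function $\Xi$ is bounded below by~\eqref{eq:norm}. Thus, if $O<G$ is the stabiliser of a point of $Y$, then $\Xi$ is bounded below on $OS$. By~\eqref{HC} the volume of $(O\cap S^r)S$ is polynomially bounded, so $O$ has polynomial growth.

The stabiliser of a chamber at infinity of $\sB$ is an extension of a directed union of amenable open subgroups by a group of translations. So the stabiliser of a chamber at infinity of $Y$ is amenable and co-compact. The action on these chambers is strongly proximal: a regular translation contracts the big cell to a point, and almost every translate of a given probability measure is carried by the big cell. The chamber space is therefore the Furstenberg boundary, which does not change on passing to finite index.
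\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
For the listed groups, a minimal parabolic subgroup or the stabiliser of an end is co-compact and amenable. Rapid decay follows from the classical estimates of $\Xi$ by Herz's argument; see~\cite{He,CPS,Vi}.

Conversely, a simple group is either connected, and then a Lie group, or totally disconnected. In the second case $G=G_1$ acts faithfully on $\sB$, preserving types. The stabiliser $O$ of a vertex is compactly generated of polynomial growth, hence compact-by-virtually nilpotent. We show that it is compact. (If $\sB$ is a point, the argument below applies with $O=G$.)

Consider the continuous real characters of finite index open subgroups of $O$, two of them being identified if they agree on a smaller such subgroup. They form a finite-dimensional space, on which $G$ acts because it commensurates $O$. A finite index subgroup of $O$ acts trivially, so $G$ acts trivially by simplicity. Each element of the space therefore extends uniquely to the stabiliser of any face.

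The group $G$ is transitive on the chambers of $\sB$, by~\cite[Thm.~1.1]{CC} applied to the closure of its image. Hence it is the amalgam of the stabilisers of the faces of one chamber~\cite[II.12]{BH}. So each element of the space extends to a character of $G$, and must vanish. Thus $O$ is compact and $G$ is closed in $\Aut(\sB)$.

Suppose that $\sB$ has several factors. An element which is elliptic on one factor and hyperbolic on another has non-trivial scale. Its contraction group is then non-trivial and acts trivially on the first factor, contradicting simplicity. So $\sB$ is irreducible. If it is a tree, we are done.

Otherwise $\Aut(\sB)/\mathbf{G}(k)^+$ is compact. The contraction groups of $G$ then lie in $\mathbf{G}(k)^+$, and so does $G$ by simplicity. For a regular translation $a\in G$, the groups $\con(a^{\pm1})$ are transitive on the two big cells. They are contained in the unipotent radicals of two opposite minimal parabolic subgroups, which act simply transitively on those cells. Hence $G$ contains both radicals, and $G=\mathbf{G}(k)^+$.
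\end{proof}

\begin{rem*}
Polynomial, rather than merely subexponential, bounds are what makes $P/N$ nilpotent in Lemma~\ref{lem:nil}, and hence what makes the rank of $Y$ finite. We do not know whether, in the absence of any estimate, every homogeneous Furstenberg boundary is a possibly infinite product of the chamber spaces that appear above.
\end{rem*}

\end{document}
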